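\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\rot}{rot}

\begin{document}
\title[Turaev-Viro invariants of finite tensor categories]{Turaev-Viro and Reshetikhin-Turaev invariants of arbitrary finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
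We prove that $Z_{TV,\C}=Z_{RT,Z(\C)}$ for every finite tensor category $\C$, without assuming that it is semisimple, pivotal or unimodular. Both sides are constructed as invariants of closed spin 3-manifolds containing a ribbon graph. We also obtain an exact surgery formula for the Kuperberg invariant of any framed 3-manifold and any finite-dimensional Hopf algebra, which shows that this invariant is a gauge invariant.
\end{abstract}
\maketitle

\section*{Introduction}

Balsam \cite{Ba} and Turaev and Virelizier \cite{TV} proved that the Turaev-Viro invariant of a spherical fusion category $\C$ equals the Reshetikhin-Turaev invariant of its Drinfeld center $Z(\C)$. For non-semisimple spherical categories, the state sum is replaced by the chromatic invariant of \cite{CGPT,CGPV}, and the surgery invariant by that of Lyubashenko \cite{Ly}. Bridges, Cui and Geer \cite{BCG} recently proved that these agree, extending work of Reina on Hopf algebras. Their categories are pivotal and unimodular, with a two-sided modified trace.

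Beyond the spherical case, the known results concern Hopf algebras. Kuperberg \cite{Ku} defined an invariant of framed 3-manifolds from any finite-dimensional Hopf algebra $H$. Sawin \cite{Sa} defined a framed surgery invariant from the double of $H$ and conjectured that the two coincide. Chang and Cui \cite{CC} proved an equality of this kind when the double is ribbon, for some framing and some 2-framing, and asked about all framings. Chang, Ng and Wang asked whether Kuperberg's invariant depends only on the tensor category $H$-mod. This is known for lens spaces and several further examples; see \cite{CWZ}.

In this paper $\C$ is any finite tensor category. We define a state sum $\la\HH,\Ga\ra$ for a Heegaard diagram $\HH$ of a closed spin 3-manifold containing a ribbon graph $\Ga$, and an evaluation $\tau(L,\Ga)$ in $Z(\C)$ for an even surgery link $L$. Theorem~\ref{t:main} says that
\[
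q^{-\delta(\HH)}\la\HH,\Ga\ra=q^{(3\sigma(L)-2|L|)/4}\,\tau(L,\Ga),
\]
and that both sides are topological invariants. Here $q$ is a root of unity attached to $\C$, equal to $1$ if $\C$ is unimodular. The number $\delta(\HH)$ depends on the diagram alone, not on $\C$ or $\Ga$. Theorem~\ref{t:kup} identifies Kuperberg's invariant with the right side times an explicit power of $q$, for every $H$ and every framing. Gauge invariance follows.

As in \cite{Ba} and \cite{BCG}, we allow graphs colored by the center and prove a surgery formula. Chromatic maps come from \cite{CGPT,CGPV}, and the latter paper proves that they exist in every finite tensor category. To use them without a spherical structure we add lines colored by the distinguished invertible object. These lines are a categorical version of Kuperberg's twist fronts.

Section 1 sets up the graphical calculus. In Section 2 we define the state sum and prove its invariance. Section 3 treats the sphere, and Section 4 contains computations with Hopf algebras. The surgery formula and the main theorems are in Section 5. The longer proofs are collected in the appendix.

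\section{Preliminaries}

Let $\C$ be a finite tensor category over an algebraically closed field $\kk$ of any characteristic. We use the following facts from \cite{EGNO,ENO}. The tensor product is exact. Projective and injective objects coincide, and form an ideal stable under duals. The socle $D$ of the projective cover $P_0$ of $\one$ is invertible, and $\C$ is called \emph{unimodular} if $D\cong\one$. The center $\Z=Z(\C)$ is a unimodular finite tensor category. The forgetful functor $\Z\to\C$ has exact adjoints, so it preserves projectives.

Our conventions are as follows.
\begin{enumerate}
\item Tensor products and duals are strict, and $XY$ means $X\otimes Y$. The $n$-fold left dual is $X^{[n]}$, for $n\in\mathbb Z$. Thus $\ev:X^{[1]}X\to\one$ and $\coev:\one\to XX^{[1]}$.
\item Diagrams are read upward. The index $n$ of a strand rises by one at each counterclockwise half-turn. A coupon $f$ turned through a full counterclockwise turn becomes $f^{[2]}$.
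\item The half-braiding $h_{V,Y}:VY\to YV$ of $V\in\Z$ is drawn with $V$ on top.
\item We identify $D^{[2]}$ with $D$ so that the cups and caps of $D$ are mutually inverse.
\item Coends are taken over projective objects.
\end{enumerate}

Fix $\pi:P_0\to\one$ and $\iota:D\to P_0$, both nonzero. Let $P$ be projective, $a:P\to\one$ and $b:D\to P$. Write $a=\pi\tilde a$ and define $\la a,b\ra\in\kk$ by $\tilde ab=\la a,b\ra\iota$. This does not depend on $\tilde a$: if $\tilde ab\neq0$, then $\tilde a$ is injective on a summand of $P$ isomorphic to $P_0$, so $a\ne0$.

The pairing is natural in $P$. Among indecomposable $P$, only $P_0$ gives nonzero spaces, and these are one-dimensional. Hence the pairing is perfect, and every natural pairing is a multiple of it. Its copairing
\[
\Omega_P=\sum_i a_i\otimes b_i\in\Hom(P,\one)\otimes\Hom(D,P)
\]
is natural too: a morphism may be moved from the input of $a_i$ to the output of $b_i$. Define $q\in\kk^\times$ by
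\begin{equation}\label{e:q}
\Omega_{P^{[2]}}=q\sum_i a_i^{[2]}\otimes b_i^{[2]}.
\end{equation}
Fix a fourth root of $q$, equal to $1$ if $q=1$. We write $x\doteq y$ if $x=q^ey$ for an integer $e$ determined by the unlabelled pictures. In particular, $e$ is the same for all fields, categories and labels.

The next lemma gives the Radford isomorphism of \cite{ENO} in the form we need; compare \cite{SS}.

\begin{lemma}\label{l:omega}
\begin{enumerate}
\item There is a unique natural isomorphism $r_Y:DY\to Y^{[4]}D$ with the following property. For $Q$ projective, $\Omega_{X^{[2]}Q}$ is obtained from $\Omega_{QX}$ by bending the $X$-legs round the far sides of the two coupons, with $r^{-1}$ at the crossing with the $D$-leg. Moreover $r_{XY}=(1\otimes r_Y)(r_X\otimes1)$.
\item $\Omega_{P^{[1]}D}=\sum_i\ev_P(1\otimes b_i)\otimes(a_i^{[1]}\otimes1_D)$.
\item $r_D=q^{\pm1}$, with a sign independent of $\C$. If $D^{\otimes m}\cong\one$, then $q^m=1$.
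\end{enumerate}
\end{lemma}
\begin{proof}
(1) Bending legs and applying the pairing give isomorphisms
\[
\Hom(DX^{[-1]},Q)\cong\Hom(QX,\one)^*\cong\Hom(X^{[2]}Q,\one)^*\cong\Hom(X^{[3]}D,Q),
\]
natural in $X$ and in the injective object $Q$. By Yoneda's lemma they come from a unique isomorphism $r_{X^{[-1]}}$. Bending two legs one after the other proves the product rule.

(2) By naturality,
\[
\la a,b\ra=\la\ev_P,a^{[1]}\otimes b\ra=\la\ev_P(1\otimes b),a^{[1]}\otimes1_D\ra .
\]

(3) Take $P=QX$ with both factors nonzero and projective. Apply (1) to $X$ and then to $Q$. By naturality of $r$, this turns $a_i\otimes b_i$ into $a_i^{[2]}\otimes b_i^{[2]}\kappa$, where $\kappa$ is a curl of $D$ with one crossing. Thus $\kappa=q$, and smoothing the crossing gives $\kappa=r_D^{\pm1}$. The last claim follows from the product rule.
\end{proof}

We may therefore draw oriented \emph{$D$-lines} over any diagram, using $r$, its inverse and their mates at crossings. The index of a strand rises by four when it crosses a $D$-line from the right to the left. Moving a $D$-line over a coupon $f$ changes it to $f^{[\pm4]}$. Small $D$-circles may be erased, oriented saddle moves are allowed, and smoothing a crossing of two $D$-lines costs a factor $q^{\pm1}$.

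For $G$ projective put $\nu G=DG^{[-2]}$. Bending the legs $G^{[-1]}$ in $\Omega_{WG^{[-1]}}$ gives an element
\[
\sum_i a_i'\otimes b_i'\in\Hom(W,G)\otimes\Hom(\nu G,W).
\]
It is the copairing of a perfect pairing, natural in $G$ and in $W\in\C$. The following is a form of Higman's criterion.

\begin{lemma}\label{l:norm}
Let $F:\C\to\C$ be an exact linear functor with projective values. The formula $N(x)_W=\sum_i b_i'\,x\,F(a_i')$ defines an isomorphism
\[
N:\int^G\Hom(FG,\nu G)\longrightarrow\Nat(F,\mathrm{id}).
\]
\end{lemma}
\begin{proof}
See Section~\ref{s:app}.
\end{proof}

Let $\epsilon:E\to\one$ be an epimorphism with $E$ projective. A \emph{chromatic map} is a morphism $c:GE\to DG^{[-2]}$, with $G$ projective, such that
\begin{equation}\label{e:chrom}
\sum_i b_i'\,c\,(a_i'\otimes1_E)=1_W\otimes\epsilon\qquad\text{for all }W.
\end{equation}
Lemma~\ref{l:norm}, with $FW=WE$, shows that chromatic maps exist and that they all have the same class in the coend. By \eqref{e:q}, $q^{-1}c^{[2]}$ is chromatic for $\epsilon^{[2]}$.

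The center need not be ribbon. However, each $V\in\Z$ has an isomorphism $\gamma_V:V\to V^{[4]}$, given by a double curl of writhe zero.

\begin{lemma}\label{l:central}
For $V\in\Z$ we have $r_V=(\gamma_V\otimes1)h_{V,D}^{-1}$.
\end{lemma}
\begin{proof}
See Section~\ref{s:app}; compare \cite[Section 6]{ENO}.
\end{proof}

Let $\R$ be the category of pairs $(V,p)$, where $p:V\to V^{[2]}$ is an isomorphism in $\Z$ with $p^{[2]}p=\gamma_V$. Its morphisms are those of $\Z$ which commute with $p$. This is the ribbon extension of \cite{RT}: it is pivotal and braided, and the condition on $p$ says that the two twists agree. If $\Z$ is ribbon, it embeds in $\R$. On an $\R$-colored strand we identify all even duals by means of $p$. By Lemma~\ref{l:central}, it does not matter whether such a strand passes over or under a $D$-line.

For every $V\in\Z$, the object $V\oplus V^{[2]}$ lies in $\R$, with $p$ given by $\gamma_V$ and the identity. So we can fix an epimorphism $\epsilon:E\to\one$ in $\R$ with $E$ projective in $\Z$.

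\section{Handlebodies}

Let $M$ be a closed connected oriented 3-manifold with spin structure $s$. Remove an open ball to get $M^\circ$, and mark a disk in $\partial M^\circ$. Let $\Ga\subset M^\circ$ be an $\R$-colored ribbon graph. It may have free ends along an interval in the marked disk; let $V_\Ga$ be the product of their colors.

Write $M^\circ$ as a handlebody $U$, whose boundary contains the marked disk, with 2-handles attached along $\beta_1,\dots,\beta_n$. Let $\Sigma$ be $\partial U$ minus the marked disk, and let $\alpha_1,\dots,\alpha_n\subset\Sigma$ be a complete system of meridians of $U$.

Cut $\Sigma$ along the $\alpha_i$ and lay it out in a rectangle, with $U$ above the page. We arrange that the two copies of $\alpha_i$ bound upright boxes $A_i$ and $B_i$, glued by a reflection which takes the bottom of $A_i$ to the top of $B_i$. All strands cross $\alpha_i$ vertically along this side. The rest of $\alpha_i$ is called its \emph{gap}.

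For a closed curve $K$, let $\rot(K)$ be the total counterclockwise turning of its planar arcs. There is a spin structure on $U$ for which a simple closed curve $K\subset\Sigma$ is bounding exactly when $\rot(K)$ is odd. Turning one box through a full turn changes this structure by the class dual to $\alpha_i$. We can therefore require it to be $s|_U$, and then each $\rot(\beta_j)$ is odd.

Decorate the picture as follows.
\begin{enumerate}
\item Orient each $\beta_j$, and insert an upright chromatic coupon at a point where it runs upward.
\item Push $\Ga$ into $U$ and project it to $\Sigma$. It passes over the $\beta_j$, and its ends lie on the bottom edge of the rectangle.
\item Add \emph{feed lines} colored by $E$. They start on the bottom edge, to the right of $\Ga$, and pass over the $\beta_j$. One of them ends at the $E$-leg of each chromatic coupon. For each $i$, one more passes through $\alpha_i$ and then ends in $\epsilon$.
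\item Over all this draw an embedded system $d$ of $D$-lines, closed components being allowed. It starts at the $D$-legs of the chromatic coupons and ends at the bottoms of the boxes $B_i$. We require
\begin{equation}\label{e:wind}
\rot(\beta_j)+2\,d\cdot\beta_j=1\qquad\text{for all }j,
\end{equation}
where a passage of $\beta_j$ from the right of $d$ to its left counts $+1$.
\end{enumerate}
Such a $d$ exists, since $\rot(\beta_j)$ is odd and we can add curves dual to the $\beta_j$. We call the planar picture with the data (1) and (4) a \emph{diagram} $\HH$ of $(M,s)$.

Condition \eqref{e:wind} says that the strand which leaves a coupon as $G^{[-2]}$ returns as $G$. The strands through $\alpha_i$ have a projective total label $P$, because of the feed line. Fill $A_i$ and $B_i$ with the two factors of $\Omega_P$ and evaluate. The result is a morphism $V_\Ga E^{\otimes2n}\to\one$ in $\C$.

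\begin{lemma}\label{l:feed}
This morphism has the form $\la\HH,\Ga\ra\otimes\epsilon^{\otimes2n}$. The morphism $\la\HH,\Ga\ra:V_\Ga\to\one$ does not depend on the chromatic maps, on $(E,\epsilon)$, or on the feed lines.
\end{lemma}
\begin{proof}
A morphism $G\to G'$ can be slid once round $\beta_j$, by naturality of $h$, $r$ and $\Omega$. So the value depends only on the class of $c$ in the coend.

Now bring a second feed line $(E',\epsilon')$, with chromatic map $c'$, to the same coupon. Both $c\otimes\epsilon'$ and $c'(1\otimes\epsilon\otimes1)$ are chromatic for $\epsilon\otimes\epsilon'$, so they give the same value. A line ending in $\epsilon$ or $\epsilon'$ can be retracted to the bottom edge. Hence the values $\Phi$ and $\Phi'$ for the two feed lines satisfy $\Phi\otimes\epsilon'=\Phi'(1\otimes\epsilon\otimes1)$. It follows that $\Phi$ factors through $\epsilon$ and $\Phi'$ through $\epsilon'$, with the same quotient. The same argument applies to two feed lines through $\alpha_i$.
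\end{proof}

\begin{lemma}\label{l:handlebody}
Up to $\doteq$, the state sum depends only on $U$, on $s|_U$, and on the isotopy classes of $\Ga$ in $U$ and of the oriented system $\beta$ in $\Sigma$.
\end{lemma}
\begin{proof}
See Section~\ref{s:app}.
\end{proof}

We may thus write $\la U,\beta,\Ga\ra$. Call $\beta_1$ \emph{primitive} if some meridian disk of $U$ meets it exactly once. In that case the union $U'$ of $U$ with the first 2-handle is again a handlebody.

\begin{lemma}\label{l:cancel}
If $\beta_1$ is primitive, then $\la U,\beta,\Ga\ra\doteq\la U',\beta\setminus\beta_1,\Ga\ra$, for either orientation of $\beta_1$.
\end{lemma}
\begin{proof}
Let $\alpha_1$ meet $\beta_1$ once. By sliding over $\alpha_1$, we make the other $\alpha_i$ and the projection of $\Ga$ miss $\beta_1$. A neighborhood of $\alpha_1\cup\beta_1$ is a punctured torus, and the other strands cross it in parallel arcs through $\alpha_1$. Passing to $U'$ replaces this torus by a disk crossed by the same arcs.

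Choose a diagram for $U'$ in which these arcs are vertical, with total label $W$, and in which $d$ misses the disk. Replace $1_W\otimes\epsilon$ by the left side of \eqref{e:chrom}. This adds two boxes, a curve with $\rot=1$ passing once through them, and a short $D$-line. The result is a diagram for $(U,\beta)$ with the same value. The orientation of $\beta_1$ only decides which side of $\alpha_1$ is called $A_1$.
\end{proof}

\begin{theorem}\label{t:inv}
Up to $\doteq$, the state sum depends only on $(M,s,\Ga)$.
\end{theorem}
\begin{proof}
Any two of our decompositions of $M^\circ$ are related by isotopies, handle slides and stabilizations away from the marked disk \cite[Section 2]{JTZ}. Two ways of pushing $\Ga$ into $U$ differ by isotopies in $U$ and slides over the $\beta_j$. Lemmas~\ref{l:handlebody} and~\ref{l:cancel} cover everything except reversing some $\beta_j$ and sliding a strand over it.

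Add to $U$ a neighborhood of a chord of the core disk of the $j$-th 2-handle. This splits the 2-handle in two, attached along primitive curves $\beta'$ and $\beta''$. Cancelling $\beta'$ gives back $(U,\beta)$, with $\beta_j$ oriented like $\beta''$. Cancelling $\beta''$ gives it back with $\beta_j$ oriented like $\beta'$. The two orientations can be chosen independently, so the orientation of $\beta_j$ is irrelevant.

A slide over $\beta_j$ is a slide over $\beta'$ followed by a slide over $\beta''$. A slide over a primitive curve becomes an isotopy when that curve is cancelled, so it does not change the value.
\end{proof}

We write $\la M,s,\Ga\ra$ for the state sum, taken up to $\doteq$.

\section{Sphere}

The diagram of $S^3$ of genus zero has no curves and no boxes. Its state sum is the Reshetikhin-Turaev evaluation $F(\Ga)$ in the ribbon category $\R$. It remains to find the color for a surgery link.

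Apply Section 1 to $\Z$, for which $D=\one$ and $q=1$. Its chromatic maps have the form $c':ZE\to Z^{[-2]}$, with $Z$ projective in $\Z$. They depend on the scale of the pairing of $\Z$, which the next lemma fixes. In the unimodular case, the chromatic maps of $\Z$ and $\C$ are compared in \cite{BCG}. The morphism $e_W$ in our proof expresses the twisted Frobenius property of the forgetful functor; see \cite{Sh}.

\begin{lemma}\label{l:key}
The pairing of $\Z$ has a unique scale with the following property. Let $c'$ be chromatic in $\Z$, let $c$ be chromatic in $\C$, and let $V\in\C$ be projective with $\Omega_V=\sum a_i\otimes b_i$. Then
\[
x=h_{Z^{[-2]},V}\,(c'\otimes1_V)\qquad\text{and}\qquad
y=\sum_i(b_i\otimes1)\,c\,(1_{GE}\otimes a_i)
\]
have the same class in $\int^{G\in\C}\Hom(GEV,VG^{[-2]})$.
\end{lemma}
\begin{proof}
See Section~\ref{s:app}.
\end{proof}

In the picture of $x$, a $\Z$-colored strand passes over $V$. In the picture of $y$, the strand is $\C$-colored, and $V$ goes under it through a new pair of boxes.

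We can choose $c'$ in $\R$. Indeed, start with a chromatic map $c'$ for some $\epsilon_0:E_0\to\one$ in $\Z$. Enlarge $Z$ to $Z\oplus Z^{[2]}$, extending $c'$ by zero, so that $Z\in\R$. Then $(c',c'^{[2]})$ is chromatic for $E=E_0\oplus E_0^{[2]}$. It commutes with $p$, because $\gamma$ is natural and monoidal. From now on we use such an $E$ and $c'$.

To color a framed knot \emph{red} means to color it by $Z$, insert the coupon $c'$, and run its $E$-leg to the marked disk. A red knot is thus an ordinary $\R$-colored graph.

A framed link $L\subset S^3$ is \emph{even} if all its framings are even. The 4-manifold $W_L$ obtained by attaching 2-handles along $L$ is then spin. Every closed connected spin 3-manifold is the boundary of some $W_L$ \cite{Ka}. For $\Ga$ disjoint from $L$, define $\tau(L,\Ga):V_\Ga\to\one$ by
\begin{equation}\label{e:tau}
F(\Ga\cup L_{\mathrm{red}})=\tau(L,\Ga)\otimes\epsilon^{\otimes|L|}.
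\end{equation}
That this factorization exists, and is independent of the choices, will be shown in Section 5. We write $\sigma(L)$ for the signature of $W_L$.

\section{Computations with Hopf algebras}

Let $\C=H$-mod. Choose $\Lambda\in H$ and $\mu\in H^*$ with
\[
\Lambda x=\varepsilon(x)\Lambda,\qquad\mu(x_1)x_2=\mu(x)1,\qquad\mu(\Lambda)=1.
\]
Define grouplike elements $\chi$ and $g$ by $x\Lambda=\chi(x)\Lambda$ and $x_1\mu(x_2)=\mu(x)g$. We use the standard identities \cite{Ra}
\[
S^2\Lambda=\chi(g)\Lambda,\qquad\mu S^2=\chi(g)\mu,\qquad\Lambda_1\,\mu(S^{-1}\Lambda_2)=1.
\]

Here $D=\kk\Lambda$. Testing on $P=H$ shows that, for a suitable scale of the pairing, the linear map $\sum b_ia_i$ is the action of $\Lambda$. On $X^{[m]}$ an element $x$ acts by $S^m(x)$, transposed if $m$ is odd. Therefore $q=\chi(g)$.

Equation \eqref{e:chrom} reads $\Lambda_1\Tr_G(S^{-1}(\Lambda_2)c)=\epsilon$. Since $\Lambda_1\otimes\Lambda_2$ is nondegenerate, we get
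\begin{equation}\label{e:mu}
\Tr_G(xc)=\mu(x)\,\epsilon\qquad(x\in H).
\end{equation}

The center is the category of modules over the double, with $R$-matrix $\sum e^k\otimes e_k$ for dual bases $e_k\in H$ and $e^k\in H^*$. In this convention $(ff')(x)=f'(x_1)f(x_2)$ for $f,f'\in H^*$. By \eqref{e:mu} applied to the double, $\Tr_Z(zc')=\mu'(z)\epsilon$ for a right integral $\mu'$ on the double. Take $V=H$ in Lemma~\ref{l:key}, act by an element of $H$ on the $G$-strand, and take the trace over that strand. This gives
\begin{equation}\label{e:double}
\mu'(xf)=\mu(x)f(\Lambda)\qquad(x\in H,\ f\in H^*).
\end{equation}

We will determine universal exponents by testing them on the complex Taft algebras $T_N$ of dimension $N^2$, with $N$ odd. For these, $q$ has order $N$, and we take $q^{1/4}$ of order $N$. The double is ribbon \cite{KR}, so we can take all colors in $\Z\subset\R$ and drop the requirement that $L$ be even.

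\begin{lemma}\label{l:taft}
For $T_N$, the morphism $q^{(3\sigma(L)-2|L|)/4}\tau(L,\Ga)$ is an invariant of the surgered manifold and its graph. It equals $1$ for $S^3$ with the empty graph.
\end{lemma}
\begin{proof}
By the description of $\mu'$, $\tau$ is the Hennings-Lyubashenko evaluation. It is invariant under orientation changes of $L$ and under slides of links and graphs over $L$ \cite{Ly,DGGPR}. By Kirby's theorem it suffices to check that the unknots of framing $+1$ and $-1$ have values $q^{-1/4}$ and $q^{5/4}$. A similar computation appears in \cite{CC}.

The pivotal element is $\ell\xi$, where $\ell\in H$ and $\xi\in H^*$ are the grouplike square roots of $g$ and $\chi$ \cite{KR}. Thus $\xi(\ell)=q^{1/4}$. The Drinfeld element is $u=\sum S(e_k)e^k$, its inverse is $\sum S^{-2}(e_k)e^k$, and the twist is $\ell u^{-1}\xi$. By \eqref{e:double},
\begin{align*}
\mu'(\ell u^{-1}\xi)&=\xi(\Lambda_1)\,\mu(\ell S^{-2}\Lambda_2)=q^{-1}\chi(\ell)\,\xi(\ell^{-1}g)=q^{-1/4},\\
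\mu'(\ell^{-1}u\xi^{-1})&=\xi^{-1}(\Lambda_1)\,\mu(\ell^{-1}S\Lambda_2)=q\,\xi(\ell)=q^{5/4}.\qedhere
\end{align*}
\end{proof}

\section{Surgery}

Let $K\subset M^\circ\setminus\Ga$ be a framed knot. Suppose that the restriction of $s$ to its complement extends to a spin structure $s_K$ on the surgered manifold $M_K$.

\begin{lemma}\label{l:surgery}
$\la M,s,\Ga\cup K_{\mathrm{red}}\ra\doteq\la M_K,s_K,\Ga\ra\otimes\epsilon$.
\end{lemma}
\begin{proof}
Choose a Heegaard splitting in which $K$ is the core of a handle of the handlebody complementary to $U$. Push $K$ onto $\Sigma$. It becomes a simple closed curve which meets $\beta_1$ once and misses the other $\beta_j$. Twisting it along $\beta_1$, we make its framing the surface framing. Then $(U;K,\beta_2,\dots,\beta_n)$ presents $M_K$.

The hypothesis on $s$ says that $\rot(K)$ is odd. By adding copies of $\beta_1$ to $d$, we arrange that \eqref{e:wind} holds for $K$ as well. The identifications $p$ along $K$ then cancel. Move the coupon $c'$ next to the crossing with $\beta_1$, so that the two form the morphism $x$ of Lemma~\ref{l:key}.

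Everywhere else, $K$ only passes under other strands or through boxes. Hence morphisms of $\C$ can be slid round $K$, and the value depends only on the class of $x$ in the coend. Replace $x$ by $y$. We get a diagram of genus $n+1$ with curves $K,\beta_1,\dots,\beta_n$. Its new meridian meets $\beta_1$ once and misses the other curves. Cancelling $\beta_1$ by Lemma~\ref{l:cancel} leaves $(U;K,\beta_2,\dots,\beta_n)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{t:main}
Let $\C$ be any finite tensor category, and let $L$ be an even link presenting $(M,s)$. Then
\[
Z_{RT,Z(\C)}(M,s,\Ga):=q^{(3\sigma(L)-2|L|)/4}\,\tau(L,\Ga)
\]
is an invariant of $(M,s,\Ga)$. For each diagram $\HH$ of $(M,s)$ there is a unique $\delta(\HH)\in\frac14\mathbb Z$ such that, for all $\C$ and all $\Ga$,
\[
Z_{TV,\C}(M,s,\Ga):=q^{-\delta(\HH)}\la\HH,\Ga\ra=Z_{RT,Z(\C)}(M,s,\Ga).
\]
In particular, $\la\HH,\Ga\ra=\tau(L,\Ga)$ whenever $\C$ is unimodular.
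\end{theorem}
\begin{proof}
Start from the diagram of $S^3$ of genus zero, containing $\Ga\cup L_{\mathrm{red}}$. Apply Lemma~\ref{l:surgery} to each component of $L$, and then Theorem~\ref{t:inv}. This proves that the factorization \eqref{e:tau} exists. It also shows that for each uncolored graph $\Ga$ there is an integer $e$ with
\begin{equation}\label{e:weak}
\la\HH,\Ga\ra=q^e\,\tau(L,\Ga)
\end{equation}
for all categories and all colorings.

Let $\Ga_0$ consist of 0-framed meridians of the components of $L$, each with a coupon and a leg. Choose $e$ for the graph $\Ga\cup\Ga_0$. Coloring $\Ga_0$ by $\one$ shows that this $e$ works for $\Ga$. Next take the category $T_N$-mod, color $\Ga$ by $\one$, and color $\Ga_0$ red. Surgery on $L\cup\Ga_0$ gives $S^3$, so $\tau(L,\Ga_0)\neq0$ by Lemma~\ref{l:taft}. This determines $e$ modulo every odd $N$, independently of $\Ga$. So exactly one integer $e$ works for all $\Ga$.

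Put $\delta(\HH)=e-(3\sigma(L)-2|L|)/4$. Suppose we use another even link, or other choices in \eqref{e:tau}. Testing on the same graph $\Ga_0\subset M^\circ$ and using Lemma~\ref{l:taft}, we find the same $\delta(\HH)$. This test also proves uniqueness.

Now \eqref{e:weak} is the stated equality. Its left side does not involve $L$, and its right side does not involve $\HH$, so both are invariants.
\end{proof}

If $\C$ is spherical, the pairing comes from the modified trace, and $r$ is the square of the pivotal structure. The $D$-lines and the spin structure then play no role. For empty $\Ga$, the state sum is the chromatic invariant of \cite{CGPT,CGPV}, and $\tau$ is Lyubashenko's invariant \cite[Remark 2.8]{CGHP}. So we recover the equality proved in \cite{BCG}. For spherical fusion categories in characteristic zero, the invariants are those of \cite{Ba} multiplied by $\sum_i d_i^2$.

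We turn to Kuperberg's invariant. For a framing $f$ of $M$, let $h(f)=p_1(W,f)-3\sigma(W)$ be its Hirzebruch defect, where $W$ is any compact oriented 4-manifold bounded by $M$. Framings with a given spin structure form a torsor over $\pi_3SO(3)=\mathbb Z$. A generator changes $h$ by $4$ \cite{KM}. It multiplies $Z_{Kup}$ by $q^{\pm1}$, with a sign independent of $M$ and $H$ \cite{Ku}. Let $h_0$ be the defect of the framing of $S^3$ on which $Z_{Kup}=1$ for all $H$.

For a pure braid $b$, let $L_b$ be its closure with all framings zero. Let $M_b$ be the spin boundary of $W_b=W_{L_b}$.

\begin{lemma}\label{l:braid}
For every even link $L$ there is a pure braid $b$ such that $L_b$ presents the same spin manifold and $\sigma(L_b)=\sigma(L)$.
\end{lemma}

\begin{lemma}\label{l:kup}
There are integers $k,k',k''$ with the following property. For each pure braid $b$ on $n$ strands, $M_b$ has a framing $f_b$, inducing its spin structure, such that for all $H$
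\[
Z_{Kup}(M_b,f_b;H)=q^{kn}\,\tau(L_b),\qquad p_1(W_b,f_b)=k'n+k''.
\]
\end{lemma}

Both lemmas are proved in Section~\ref{s:app}.

\begin{theorem}\label{t:kup}
Let $H$ be a finite-dimensional Hopf algebra and $\C=H$-mod. For every framing $f$ of $M$, with induced spin structure $s$,
\[
Z_{Kup}(M,f;H)=q^{(h(f)-h_0)/4}\,Z_{RT,Z(\C)}(M,s).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{l:braid} we may take $(M,s)=M_b$. Let $b$ have $n$ strands and put $\sigma=\sigma(L_b)$. Comparing $f$ with $f_b$ gives $Z_{Kup}(M,f;H)=q^{m/4}Z_{RT,Z(\C)}(M,s)$, where
\[
m=\kappa\bigl(h(f)-k'n-k''+3\sigma\bigr)+4kn+2n-3\sigma
\]
and $\kappa=\pm1$ is a universal sign. For $M=S^3$ and fixed $f$, the Taft algebras show that $m$ does not depend on $b$.

The K3 surface gives an even link presenting $S^3$ with nonzero signature. By Lemma~\ref{l:braid} it gives a pure braid with these properties. Comparing this braid with its mirror image shows that $\kappa=1$. Hence $m-h(f)$ is an affine function of $n$ alone. Split unions of Hopf links present $S^3$ for every even $n$, so this function is constant. The normalization on $S^3$ shows that the constant is $-h_0$.
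\end{proof}

\begin{corollary}
Let $H$ and $H'$ be finite-dimensional Hopf algebras over any field, with equivalent tensor categories of modules. Then $Z_{Kup}(M,f;H)=Z_{Kup}(M,f;H')$ for every closed framed 3-manifold.
\end{corollary}
\begin{proof}
Extend scalars to the algebraic closure. The number $q$ and the evaluation $\tau$, including the scale in Lemma~\ref{l:key}, are defined by the tensor category alone.
\end{proof}

Theorem~\ref{t:kup} is an identity of the form conjectured in \cite{Sa}, although we have not compared the normalization used there with ours. Two matters remain open. We have no closed formula for $\delta(\HH)$ for a general diagram; it is found by counting powers of $q$ along a sequence of moves. Also, we have compared invariants of closed manifolds with graphs, and have not constructed an isomorphism of TQFTs.

\section{Appendix: Some Proofs}\label{s:app}

\subsection*{Proof of Lemma~\ref{l:norm}}
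Write $\C=A$-mod and $F=B\otimes_A-$ for a bimodule $B$. It is flat on the right because $F$ is exact. For a simple left module $S$ and a simple right module $S'$,
\[
\Tor_1^{A\otimes A^{op}}(B,S\otimes S')\cong\Tor_1^A(S',FS)=0.
\]
All simple bimodules have the form $S\otimes S'$, so $B$ is a projective bimodule. Since $N$ is natural in $F$, we may assume that $FW=\Hom(Q,W)\otimes_\kk Q'$ with $Q$ and $Q'$ projective.

The target of $N$ is then $\Hom(Q',Q)$, by Yoneda's lemma. By the pairing, the source is
\[
\int^G\Hom(\nu G,Q)\otimes\Hom(Q',\nu G)=\Hom(Q',Q).
\]
For $x=\phi\otimes\psi$ and $w:Q\to W$, we have
\[
N(x)_W(w)=\sum_i\la a_i'w,\phi\ra\,b_i'\psi=\sum_i\la a_i',w\phi\ra\,b_i'\psi=w\phi\psi.
\]
So $N$ is the identity under these identifications. \qed

\subsection*{Proof of Lemma~\ref{l:central}}
Let $X\in\Z$. Bend the $X$-legs of $a:QX\to\one$ and $b:D\to QX$ as in Lemma~\ref{l:omega}(1), but use $h\gamma^{-1}$ in place of $r^{-1}$. The $X$-strand can now be slid over each coupon.

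This turns the bent morphisms into $at$ and $t'b$. Here $t:X^{[2]}Q\to QX$ consists of one crossing and one curl, and $t'$ is the mirror image of $t$ together with the double curl. In $tt'$ the two crossings with $Q$ cancel. The remaining $X$-strand has writhe zero and rotation number zero, so $tt'=1$. Hence $\la at,t'b\ra=\la a,b\ra$. The uniqueness of $r$ gives the lemma for $V=X^{[-1]}$. \qed

\subsection*{Proof of Lemma~\ref{l:handlebody}}
By Lemma~\ref{l:feed}, feed lines may be rerouted at any time. We allow $D$-lines to cross each other, since smoothing changes the value by a universal power of $q$.

\emph{Isotopies in $\Sigma$.} These are generated by planar isotopies and two further moves. Passing a coupon, a crossing or a critical point through $\alpha_i$ is naturality of $\Omega$. Passing a strand across a gap, and so across the end of a $D$-line, is Lemma~\ref{l:omega}(1). A coupon which makes a full turn, or passes under a $D$-line, is replaced by an even dual. For a coupon of $\Ga$ this changes nothing. For a chromatic coupon it gives a chromatic map times a universal power of $q$. So $d$ and the rest of the picture can be isotoped independently.

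\emph{The $D$-lines.} Let $d$ and $d'$ both satisfy \eqref{e:wind}. The cycle $d-d'$ has zero intersection with every $\beta_j$, so it is homologous to a combination of the $\beta_j$. Sliding the $j$-th chromatic coupon once round $\beta_j$ changes $d$ by $\pm\beta_j$. We can also add a small loop round any endpoint of $d$, by creating a circle and moving it across that endpoint.

We may therefore assume that $d-d'$ is null-homologous in $\Sigma$ with small disks round the endpoints removed. After smoothing crossings, $d$ and $d'$ are regular fibers of two maps to $S^1$ which are homotopic relative to the boundary. They are then related by isotopies, saddle moves, and births and deaths of circles. These preserve the value.

\emph{The planar picture.} Turn $A_i$ and $B_i$ through a half-turn in the same direction, and extend the $D$-line ending at $B_i$ through $\alpha_i$ to the other side. This exchanges the roles of the two boxes and does not change the spin structure. It preserves the value, by Lemma~\ref{l:omega}(2) and the removal of one $D$-circle. The position of a gap can be changed by an isotopy of $\Sigma$.

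Once the sides and gaps agree, two planar pictures differ by a planar isotopy and by full turns of the boxes. Since the spin structures agree, the numbers of turns of $A_i$ and $B_i$ have the same parity. Turning both boxes once costs $q^{\pm1}$, by \eqref{e:q}. Turning $A_i$ twice replaces its coupon by a fourfold dual, and this is undone by a $D$-circle round $A_i$.

\emph{The meridians.} Complete systems of meridians are related by isotopies and slides. A slide of $\alpha_i$ over $\alpha_j$ moves one box of $\alpha_j$ through $\alpha_i$. This is again naturality of $\Omega$.

\emph{The graph.} An isotopy of $\Ga$ in $U$ consists of Reidemeister moves, moves over the $\beta_j$ and their coupons, and moves of a strand over a box $A_i$. By Lemma~\ref{l:central}, we may put $\Ga$ above the $D$-lines. The first kind of move holds because $\R$ is ribbon. The others hold by naturality of the half-braiding, and because the coupons of $\Ga$ commute with it. \qed

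\subsection*{Proof of Lemma~\ref{l:key}}
Let $I:\C\to\Z$ be left adjoint to the forgetful functor, with unit $\eta$. By \cite{BV,Sh}, $IW=\int^VV^{[1]}WV$, with structure maps
\[
i_V=(\ev\otimes1)(1\otimes h_{IW,V})(1\otimes\eta_W\otimes1).
\]
For $b:D\to V$, define $\bar b:DV^{[1]}\to\one$ by $\bar b\otimes1_D=1_D\otimes\ev(1\otimes b)$. By naturality of $\Omega$, there is a natural morphism $e_W:D\otimes IW\to W$ with
\[
e_W(1\otimes i_V)=\sum_i\bar b_i\otimes1_W\otimes a_i .
\]
Taking $V=P_0$ shows that $e_W\neq0$ for $W\neq0$.

We claim that there is a scalar $\lambda\ne0$ such that
\begin{equation}\label{e:claim}
\la\hat a\eta_W,\;e_W(1\otimes\hat b)\ra_\C=\lambda\,\la\hat a,\hat b\ra_\Z
\end{equation}
for all projective $Z\in\Z$ and all $\hat a:IW\to Z$ and $\hat b:Z^{[-2]}\to IW$ in $\Z$.

First let $Q\in\C$ be projective, and take $\hat a:IQ\to\one$ and $\hat b:\one\to IQ$. The same two expressions define pairings between $\Hom(Q,\one)$ and $\Hom_\Z(\one,IQ)$. Both are natural in $Q$, and the second is perfect. Only $Q=P_0$ contributes among indecomposables, so the first is $\lambda$ times the second for some $\lambda$.

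Next let $X\in\Z$, and let $\varphi:I(WX)\to I(W)X$ be adjoint to $\eta_W\otimes1$. It satisfies $\varphi\,i_V=(i_V\otimes1)(1\otimes h_{X,V})$, so it is an isomorphism. Since $(a_i\otimes1)h_{X,V}=1\otimes a_i$, we get
\[
e_{WX}=(e_W\otimes1)(1\otimes\varphi).
\]
Now take $X=Z^{[-1]}$ and $Q=WX$. Applying the first case to $\ev(\hat a\otimes1)\varphi$ and $\varphi^{-1}(\hat b\otimes1)\coev$ gives \eqref{e:claim}.

If $\lambda$ were zero, then $e_W(1\otimes\hat b)=0$ for all $\hat b$, because $\hat a\eta_W$ ranges over all of $\Hom(W,Z)$. Taking $\hat b$ to be an epimorphism would give $e_W=0$. So $\lambda\neq0$, and we rescale the pairing of $\Z$ to make $\lambda=1$.

Put $FW=DV^{[1]}WEV$. Bending $V$ and tensoring with $D$ identifies the coend in the lemma with $\int^G\Hom(FG,\nu G)$. By Lemma~\ref{l:norm} it suffices to compare $N(x)$ and $N(y)$. Equation \eqref{e:chrom} in $\C$ gives
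\[
N(y)_W=\sum_i\bar b_i\otimes1_W\otimes\epsilon\otimes a_i .
\]

To compute $N(x)$, take dual bases $\hat a_j,\hat b_j$ in $\Z$. By \eqref{e:claim}, the morphisms $\hat a_j\eta_W$ and $e_W(1\otimes\hat b_j)$ are dual bases in $\C$. Each $\hat b_j$ commutes with the half-braiding. Equation \eqref{e:chrom} in $\Z$ gives $\sum_j\hat b_jc'(\hat a_j\otimes1)=1_{IW}\otimes\epsilon$. Therefore
\[
N(x)_W=e_W(1\otimes i_V)(1_{DV^{[1]}W}\otimes\epsilon\otimes1_V)=N(y)_W .
\]
This morphism is nonzero for $V=P_0$ and $W\ne0$, so the scale is unique. \qed

\subsection*{Proof of Lemma~\ref{l:braid}}
Write $L$ as a closed braid. After Markov stabilizations, its framing is the blackboard framing. Each component has even writhe, and hence an odd number of strands.

Suppose a component $K$ has several strands. After conjugation, the first two strands belong to $K$. For either sign, write the braid as $\sigma_1^{\pm1}b'$. In the closure of $b'$, the component $K$ splits into $K_1$ and $K_2$, and $K$ is their sum along a half-twisted band.

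Let $O$ be the 0-framed boundary of a thin disk which is transverse to the band along its core and meets each $K_i$ once. Give $K_1$ and $K_2$ any even framings whose sum, plus $2\operatorname{lk}(K_1,K_2)$, is the framing of $K$. Sliding $K_1$ over $K_2$ recovers $K$ and makes $O$ a meridian of $K_2$. Further slides split off $K_2\cup O$ as a 0-framed Hopf link. So the new link presents the same spin manifold and has the same signature.

Seen along the braid direction, $O$ is a figure eight round the first two strands. It is therefore the closure of one new leftmost strand, which follows the figure eight in the direction required by its crossing. Repeating this step gives a pure braid.

A component with $m$ strands is split $m-1$ times. The framings of its pieces may be any even numbers whose total is the sum of the $m-1$ chosen signs. Since $m-1$ is even, we can make this sum zero and take all framings zero. \qed

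\subsection*{Proof of Lemma~\ref{l:kup}}
We recall what we need from \cite{Ku}; see also \cite[Section 3.1]{CC} and \cite[Section 3]{CWZ}. The closed Heegaard surface is oriented as the boundary of $U$. It carries a vector field with a singularity of index $-1$ at a base point on each curve, and one singularity of index $2$. It also carries twist fronts, which record the second vector of the framing.

Let $\theta$ denote the rotation of a curve relative to the field, measured from its base point. Let $\phi$ count its crossings with fronts, the base point contributing $\pm\frac12$. The obstructions to extending the framing over the disks are the integers $\theta(\alpha_i)-\phi(\alpha_i)$ and $\theta(\beta_j)+\phi(\beta_j)$. When they vanish, the framing is extended over each handlebody separately, by a rule compatible with diffeomorphisms and connected sums.

Suppose that no front crosses a curve, and that $\theta(\alpha_i)=-\frac12$ and $\theta(\beta_j)=\frac12$. Then $Z_{Kup}$ is computed as follows. Distribute the coproduct of $\Lambda$ along each $\alpha_i$. At each crossing $z$, apply $S^{2(\theta_\alpha(z)-\theta_\beta(z))+1/2}$. Multiply along each $\beta_j$ and apply $\mu$.

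\emph{The diagram.} We use a bridge diagram, as in \cite{CC}. Close $b$ on the left, with the coupons at its top. Comb the braid so that each component passes over other strands only along a short arc just after its coupon. Raise these arcs, with their coupons, to tubular arches over the plane. Let $\Sigma$ be the resulting surface, let $\alpha_i$ bound the disk under the $i$-th arch, and let $\beta=L_b$.

Each $\beta_j$ runs once over its own arch and over no other. So surgery on $L_b$, pushed below $\Sigma$, makes the $\beta_j$ bound disks, and we have a diagram $\HH_b$ of $M_b$. In the plane, it is obtained by replacing each overpass $x$ by the morphism $y$ of Lemma~\ref{l:key}. Its $D$-lines are $n$ short arcs which cross nothing. Equations \eqref{e:mu} and \eqref{e:double} give $\la\HH_b\ra=\tau(L_b)$.

\emph{The invariant.} Take the constant vector field of the planar picture. It has index $2$ at the marked disk and index $-2$ at each gap. Split each of the latter singularities into two of index $-1$, at the ends of the short $D$-line. Use these as base points, and use the $D$-line as a twist front. We make the same choices for all $i$.

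Orient $\alpha_i$ from left to right along the bottom of $A_i$, and orient $\beta_j$ opposite to its direction in $\HH_b$. The orientation of $\partial U$ is opposite to that of the page. The two push-offs of $\alpha_i$ then have winding numbers $-1$ and $0$, and those of $\beta_j$ have winding numbers $1$ and $0$. Thus $\theta(\alpha_i)=-\frac12$ and $\theta(\beta_j)=\frac12$. The obstructions lie in $\{0,\pm1\}$. They are even because the spin structure extends over the disks, so they vanish. This defines $f_b$.

The tangent to $\alpha_i$ is constant along the bottom of $A_i$. Hence Kuperberg's exponent at a crossing is the index of the strand there, plus a constant. His exponent is even exactly when the tangents to $\alpha_i$ and $\beta_j$ form a positive basis, and this happens exactly when the index is even. So the constant is an even number $2k$. Operators compose from right to left, so his order of multiplication agrees with ours. Since $\mu S^2=q\mu$, we obtain
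\[
Z_{Kup}(M_b,f_b;H)=q^{kn}\la\HH_b\ra=q^{kn}\tau(L_b).
\]

\emph{The Pontryagin number.} Let $\Delta$ be a disk in the plane containing the initial feet of the arches, and let $\Delta'$ be $\Delta$ with these feet removed. The diagram $\HH_b$ is obtained from the diagram $\HH_1$ of the trivial braid by applying to $\beta$ the diffeomorphism of $\Delta'$ which represents $b$. On $\Delta'$ the vector field is constant and has no singularities. Since the framings of $b$ are zero, the holes move by translations.

It follows that $(M_b,f_b)$ is obtained from $(M_1,f_1)$ by cutting along $\Delta'$ and inserting the complement of $b$ in $\Delta\times[0,1]$, with its constant framing. Extend the stable framing over the attaching solid tori in $S^3$ as follows. Inside $\Delta\times[0,1]$ use the constant framing. What remains of each solid torus is a ball, and $\pi_2SO=0$, so there we can fix an extension independent of $b$.

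The obstruction $p_1(W_b,f_b)$ is now a sum of terms from $B^4$ and from the 2-handles. None of their boundary framings depends on $b$. Hence $p_1(W_b,f_b)=p_1(W_1,f_1)$. Finally, $\HH_1$ is a connected sum of $n$ copies of one framed diagram, so this number is an affine function of $n$. \qed

\begin{thebibliography}{DGGPR}
\bibitem[Ba]{Ba} B. Balsam, \emph{Turaev-Viro invariants as an extended TQFT II}, arXiv:1010.1222.
\bibitem[BCG]{BCG} N. Bridges, S. Cui, N. Geer, \emph{Chromatic spherical and renormalized Reshetikhin-Turaev invariants for Drinfeld centers}, arXiv:2611.06708.
\bibitem[BV]{BV} A. Brugui\`eres, A. Virelizier, \emph{Quantum double of Hopf monads and categorical centers}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem[CC]{CC} L. Chang, S. X. Cui, \emph{On two invariants of three manifolds from Hopf algebras}, Adv. Math. 351 (2019).
\bibitem[CWZ]{CWZ} L. Chang, Y. Wang, S. Zhai, \emph{On the gauge invariance of the Kuperberg invariant of certain high genus framed 3-manifolds}, arXiv:2601.19485.
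\bibitem[CGHP]{CGHP} F. Costantino, N. Geer, B. Ha\"ioun, B. Patureau-Mirand, \emph{Skein (3+1)-TQFTs from non-semisimple ribbon categories}, arXiv:2306.03225.
\bibitem[CGPT]{CGPT} F. Costantino, N. Geer, B. Patureau-Mirand, V. Turaev, \emph{Kuperberg and Turaev-Viro invariants in unimodular categories}, Pacific J. Math. 306 (2020).
\bibitem[CGPV]{CGPV} F. Costantino, N. Geer, B. Patureau-Mirand, A. Virelizier, \emph{Non-compact (2+1)-TQFTs from non-semisimple spherical categories}, arXiv:2302.04509.
\bibitem[DGGPR]{DGGPR} M. De Renzi, A. Gainutdinov, N. Geer, B. Patureau-Mirand, I. Runkel, \emph{3-dimensional TQFTs from non-semisimple modular categories}, arXiv:1912.02063.
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.
\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, \emph{An analogue of Radford's $S^4$ formula for finite tensor categories}, Int. Math. Res. Not. (2004).
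\bibitem[JTZ]{JTZ} A. Juh\'asz, D. Thurston, I. Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. 273 (2021).
\bibitem[Ka]{Ka} S. Kaplan, \emph{Constructing framed 4-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. 254 (1979).
\bibitem[KR]{KR} L. Kauffman, D. Radford, \emph{A necessary and sufficient condition for a finite-dimensional Drinfel'd double to be a ribbon Hopf algebra}, J. Algebra 159 (1993).
\bibitem[KM]{KM} R. Kirby, P. Melvin, \emph{Canonical framings for 3-manifolds}, Turkish J. Math. 23 (1999).
\bibitem[Ku]{Ku} G. Kuperberg, \emph{Noninvolutory Hopf algebras and 3-manifold invariants}, Duke Math. J. 84 (1996).
\bibitem[Ly]{Ly} V. Lyubashenko, \emph{Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. 172 (1995).
\bibitem[Ra]{Ra} D. Radford, \emph{The trace function and Hopf algebras}, J. Algebra 163 (1994).
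\bibitem[RT]{RT} N. Reshetikhin, V. Turaev, \emph{Ribbon graphs and their invariants derived from quantum groups}, Comm. Math. Phys. 127 (1990).
\bibitem[Sa]{Sa} S. Sawin, \emph{Invariants of spin three-manifolds from Chern-Simons theory and finite-dimensional Hopf algebras}, arXiv:math/9910106.
\bibitem[SS]{SS} T. Shibata, K. Shimizu, \emph{Modified traces and the Nakayama functor}, Algebr. Represent. Theory 26 (2023).
\bibitem[Sh]{Sh} K. Shimizu, \emph{On unimodular finite tensor categories}, Int. Math. Res. Not. (2017).
\bibitem[TV]{TV} V. Turaev, A. Virelizier, \emph{On two approaches to 3-dimensional TQFTs}, arXiv:1006.3501.
\end{thebibliography}

\end{document}
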